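\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Rh{\widehat{\mathbb R}}
\def\cA{\mathcal A}
\def\cD{\mathcal D}
\def\e{\varepsilon}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Density of states on regular trees]{The density of states on regular trees with singular random potentials, and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Anderson model on a regular tree of degree at least three has a bounded density of states, for every compactly supported single-site distribution. In particular the Wegner estimate holds for Bernoulli potentials, at all energies and all coupling constants. We regard the recursion for the Green function as a random conformal iterated function system with overlaps, whose alphabet is distributed like its own stationary measure. The projectional entropy of such a system is finite, and we show that this forces the stationary measure to be either purely atomic or absolutely continuous. By the same principle we answer a question of Lyons, Pemantle and Peres: the effective conductance of a non-deterministic supercritical Galton--Watson tree with finite mean has, given survival, an absolutely continuous distribution.
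\end{abstract}

\maketitle

\section{Introduction}

Let $K\ge2$ and let $\mathbb T$ be the tree in which every vertex has $K+1$ neighbours (the Bethe lattice). Let $(V_v)_{v\in\mathbb T}$ be independent copies of a bounded real random variable $V$. The \textit{Anderson model} is the operator
$$
(H\psi)(v)=\sum_{u\sim v}\psi(u)+V_v\psi(v),\qquad \psi\in\ell^2(\mathbb T),
$$
and its \textit{density of states measure} is $N(B)=\E\langle\delta_o,1_B(H)\delta_o\rangle$, where $o$ is any vertex. The model is said to satisfy the \textit{Wegner estimate} if there is a constant $C$ such that
\begin{equation}\label{wegner}
N(I)\le C|I|\qquad\text{for all intervals } I\subset\R .
\end{equation}

Estimates of this type underlie much of the theory of random operators (see \cite{AW}). Wegner \cite{We} proved \eqref{wegner} when $V$ has a bounded density, by averaging over the potential at one site. That argument gives nothing if $V$ takes only two values, and the regularity of $N$ for such \textit{Bernoulli} potentials is a long-standing problem. On $\mathbb Z^d$ one has the log-H\"older continuity of Craig and Simon \cite{CS}. On $\mathbb Z$ the estimate \eqref{wegner} is false for strong Bernoulli disorder \cite{ST}, and $N$ even has a singular component \cite{CKM}. Bourgain \cite{Bo} obtained a smooth density on $\mathbb Z$ for certain small algebraic couplings. On trees, Acosta and Klein \cite{AK} proved analyticity for distributions close to the Cauchy law, and Bordenave, Sen and Vir\'ag \cite{BSV} developed methods for excluding atoms. The result closest to ours is due to Klein \cite{Kl}. It allows Bernoulli potentials and bounds the density, but only for weak disorder and on compact subintervals of $(-2\sqrt K,2\sqrt K)$. To our knowledge, even the absolute continuity of $N$ has remained open for Bernoulli potentials on $\mathbb T$.

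\medskip

Our \textbf{main results} are the following. In Theorem \ref{main} we prove the \textit{Wegner estimate on $\mathbb T$ for every bounded $V$}, with no restriction on the energy or on the strength of the disorder. By the results just quoted, the assumption $K\ge2$ cannot be dropped.

The proof rests on Theorem \ref{dich}. It states that, under a logarithmic moment condition, a solution of a branching recursion $X\overset{d}{=}\varphi(W+X_1+\dots+X_Z)$, with $\varphi$ a M\"obius map, is \textit{either purely atomic or absolutely continuous}.

In Section 4 we bound the fractional moments of the Green function. We then show in Theorem \ref{gw} that the \textit{effective conductance of a Galton--Watson tree} has an absolutely continuous law. This was asked by Lyons, Pemantle and Peres \cite{LPP}. Their question led Lyons \cite{Ly} to a simpler model without branching, a family of random continued fractions, whose laws can be singular (see also \cite{SSU}).

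\medskip

Our starting point is the \textit{projectional entropy} of an iterated function system (IFS) with overlaps. It was introduced by Feng and Hu \cite{FH}, and extended to random systems with infinite alphabet by Mihailescu and Urba\'nski \cite{MU}. It counts only the information about the first map that can be recovered from the projected point. The main theorem of \cite{MU} identifies the dimension of the projected measure with the ratio of this entropy to the Lyapunov exponent. So on the line the projectional entropy is at most the Lyapunov exponent, however large the alphabet is.

We use this bound in a situation where it is very restrictive. If one branch of the tree is singled out, the other branches act on it as a random IFS, and their values form the alphabet. The alphabet is therefore as rich as the unknown measure $\mu$ itself. Finite projectional entropy then says that the sum of two independent $\mu$-distributed points carries only finite information about either summand. We show that a singular continuous measure never has this property.

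The Anderson model presents \textbf{two further difficulties}. Its recursion has a pole, so atoms at infinity must be excluded and the logarithmic moment must be proved (Lemmas \ref{atoms} and \ref{moment}). Moreover, we need bounds that are uniform as the spectral parameter approaches the real axis. These come from an induction on scales (Proposition \ref{unif}). The argument uses compactness, and gives no explicit constant in \eqref{wegner}.

We mention the other ideas that we borrow. Lemma \ref{finite} is a form of an inequality going back to Furstenberg \cite{Fu}; see \cite[Theorem 1.1]{LL}. Lemma \ref{weil} adapts the proof of the converse to Haar's theorem, due to Weil and Mackey \cite{Ma}. The recursion for the Green function is from \cite{AAT}, and its conversion into a real recursion by means of Cauchy laws is used in \cite{MD}. An uncertainty principle was applied to Bernoulli potentials on $\mathbb Z$ in \cite{SVW}, and Lemma \ref{moment} contains an elementary relative of it. Comparing the $L^2$ norms of $\mu$ and $\mu*\mu$ at each scale is familiar from \cite{BG}.

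\section{Projectional entropy for the random IFS of a tree recursion.}

The group $SL_2(\R)$ acts by M\"obius maps on the circle $\Rh=\R\cup\{\infty\}$. In the angular metric, both $g$ and $g^{-1}$ are $\|g\|^2$-Lipschitz. We write $\mathrm{KL}(\nu\,\|\,\mu)=\int\log\frac{d\nu}{d\mu}\,d\nu$ if $\nu\ll\mu$, and $\mathrm{KL}(\nu\,\|\,\mu)=\infty$ otherwise.

\begin{defin}
Let $g$ be a random element of $SL_2(\R)$, and let $\mu$ be a probability measure on $\Rh$ which is \textit{stationary}, that is, $\E\, g_*\mu=\mu$. The \textit{projectional entropy} of $\mu$ is
$$
h_\mu=\E\,\mathrm{KL}(g_*\mu\,\|\,\mu).
$$
\end{defin}

This is the mutual information between $g$ and $g(X)$, where $X$ has law $\mu$ and is independent of $g$. It is also known as the Furstenberg entropy. For a countable alphabet with finite entropy it equals $H(g)-H(g\mid g(X))$, which is the quantity of \cite{FH,MU} for a Bernoulli measure. Our alphabets will be uncountable, so we bound it directly.

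\begin{lem}\label{finite}
We have $h_\mu\le\E\log(\|g\|^2+2)$. In particular, if $\E\log\|g\|<\infty$, then $g_*\mu\ll\mu$ almost surely.
\end{lem}

\begin{proof}
Let $\cD_n$ be the dyadic partition of $\Rh$ into $2^n$ equal arcs. Each element of $g^{-1}\cD_n$ meets at most $\|g\|^2+2$ elements of $\cD_n$. Hence the Shannon entropies satisfy $H_\mu(\cD_n)\le H_{g_*\mu}(\cD_n)+\log(\|g\|^2+2)$. By stationarity,
$$
\E\sum_{D\in\cD_n}g_*\mu(D)\log\frac{g_*\mu(D)}{\mu(D)}
=H_\mu(\cD_n)-\E H_{g_*\mu}(\cD_n)\le\E\log(\|g\|^2+2).
$$
The sum on the left is nonnegative and increases to $\mathrm{KL}(g_*\mu\,\|\,\mu)$ as $n\to\infty$. The lemma follows by monotone convergence.
\end{proof}

\begin{lem}\label{weil}
Let $\mu,\rho$ be probability measures on $\R$ such that $\delta_x*\mu\ll\rho$ for $\mu$-a.e.\ $x$. Then $\mu$ is either purely atomic or absolutely continuous.
\end{lem}

\begin{proof}
Define a translation invariant metric on $\R$ by
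$$
d(s,t)=\sup_{B\ \mathrm{Borel}}|\mu(B-s)-\mu(B-t)|.
$$
Convergence in $d$ implies Euclidean convergence. Closed $d$-balls are closed in the Euclidean topology, since total variation is weakly lower semicontinuous.

Let $Y$ be a Borel set of full $\mu$-measure on which $\delta_x*\mu\ll\rho$. Up to a factor $2$, the space $(Y,d)$ embeds isometrically in $L^1(\rho)$, so it is separable. Its open sets are thus countable unions of closed balls, and the identity map from $(Y,|\cdot|)$ to $(Y,d)$ is Borel. By Lusin's theorem there are $d$-compact sets of $\mu$-measure arbitrarily close to $1$. If $d$ is discrete, these sets are finite and $\mu$ is purely atomic.

Suppose that $d$ is not discrete. Fix a $d$-compact set $F$ with $\mu(F)>3/4$, and put $U=\{t:d(t,0)\le1/4\}$. If $t\in U$, then $\mu(F-t)>1/2$, so $F-t$ meets $F$. Therefore $U\subset F-F$, and $U$ is $d$-compact. It follows that $U$ is also compact in the Euclidean topology, and that the two topologies agree on $U$.

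Choose $t_n>0$ with $d(t_n,0)\to0$. As $U$ is bounded, for large $n$ there is a largest $k_n$ such that $t_n,2t_n,\dots,k_nt_n\in U$. Then $d(k_nt_n,0)\ge\frac14-d(t_n,0)$. The topologies agree on $U$, so $k_nt_n\ge c$ for some $c>0$ and all large $n$. Since $t_n\to0$ and $U$ is closed and symmetric, we get $[-c,c]\subset U$. Consequently $d(t,0)\to0$ as $t\to0$. So $\mu$ is the limit in total variation of its convolutions with the uniform laws on $[-\e,\e]$, and it is absolutely continuous.
\end{proof}

\begin{thm}\label{dich}
Let $\varphi\in SL_2(\R)$. Let $(Z,W)$ be a random pair, with $Z$ a positive integer, $W$ real, and $\P(Z\ge2)>0$. Let $X_1,X_2,\dots$ be independent of each other and of $(Z,W)$, with common law $\mu$ on $\R$. Assume that
$$
\varphi(W+X_1+\dots+X_Z)\ \text{ has law }\mu,\qquad \E\log^+|W+X_2+\dots+X_Z|<\infty .
$$
Then $\mu$ is either purely atomic or absolutely continuous.
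\end{thm}

\begin{proof}
Put $S=W+X_2+\dots+X_Z$, and let $\rho$ be the law of $X_1+S$. The measure $\mu=\varphi_*\rho$ is stationary for the random map $g(x)=\varphi(x+S)$, and $\|g\|\le\|\varphi\|(1+|S|)$. Lemma \ref{finite} gives $g_*\mu\ll\mu$, that is, $\delta_S*\mu\ll\rho$ almost surely. On the event $\{Z\ge2\}$ we have $S=X_2+S'$, with $X_2$ independent of $(Z,S')$. By Fubini's theorem there is $s'\in\R$ such that $\delta_x*\mu\ll\delta_{-s'}*\rho$ for $\mu$-a.e.\ $x$. Now apply Lemma \ref{weil}.
\end{proof}

\begin{rem}
Branching is essential. The random continued fractions of \cite{Ly} correspond to $Z\equiv1$, $\varphi(x)=x/(1+x)$ and a two-valued $W$. Their laws are singular continuous for a range of parameters.
\end{rem}

\section{Boundedness of the density of states.}

Until Theorem \ref{main} we assume that $V$ is not constant. Put
$$
\varphi(x)=-1/x,\qquad M_0=K+2+\|V\|_\infty,\qquad M=M_0+\|V\|_\infty .
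$$
The spectrum of $H$ lies in $[-M_0+1,M_0-1]$. We consider spectral parameters $z=E+i\eta$ with $|E|\le M_0$ and $0<\eta\le1$, so that $|E-V|\le M$.

Let $G(z)=\langle\delta_o,(H-z)^{-1}\delta_o\rangle$. Let $\Gamma(z)$ be the same quantity at the root of the rooted tree in which each vertex has $K$ children. Both lie in the upper half-plane. The Schur complement formula gives the standard identities (see \cite{AAT,AW})
\begin{equation}\label{rec}
\Gamma\overset d=\varphi(z-V+\Gamma_1+\dots+\Gamma_K),\qquad
G\overset d=\varphi(z-V+\Gamma_1+\dots+\Gamma_{K+1}),
\end{equation}
where the $\Gamma_i$ are copies of $\Gamma(z)$, independent of each other and of $V$.

For $\im w>0$ let $P_w$ be the Cauchy law with density $P_w(x)=\frac{\im w}{\pi|x-w|^2}$. We have $P_w*P_{w'}=P_{w+w'}$ and $\varphi_*P_w=P_{\varphi(w)}$. Define
$$
\mu_z=\E P_{\Gamma(z)},\qquad \omega_z=\E P_{z-V},
$$
and let $p_z(x)=\E P_{\Gamma(z)}(x)$ be the density of $\mu_z$. Averaging \eqref{rec}, we obtain the real recursion
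\begin{equation}\label{real}
\mu_z=\varphi_*(\omega_z*\mu_z^{*K}).
\end{equation}
Let $w=z-V+\Gamma_1+\dots+\Gamma_{K+1}$. The function $\E P_w(x)$ is the convolution of $p_z*p_z$ with a probability measure, and $\im\varphi(w)=\pi P_w(0)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{dos}
\frac1\pi\,\E\im G(z)\le\sup_x\E P_w(x)\le\|p_z\|_2^2 .
\end{equation}
Our goal is therefore to bound $\|p_z\|_2$ as $\eta\to0$. We call $\mu$ a \textit{limit law at $E\in\R$} if it is the weak limit on $\Rh$ of a sequence $\mu_{z_n}$ with $z_n\to E$. We start with the following:

\begin{lem}\label{atoms}
A limit law $\mu$ at $E$ has no atoms in $\Rh$. It satisfies $\mu=\varphi_*(\omega*\mu^{*K})$, where $\omega$ is the law of $W=E-V$.
\end{lem}

\begin{proof}
Take $K$ independent variables with law $\mu_{z_n}$, and form their sums over all subsets $\alpha\subset\{1,\dots,K\}$. Along a subsequence, the joint law of these sums converges to that of a family $(S_\alpha)$ with values in $[-\infty,\infty]$. Subfamilies indexed by subsets of disjoint sets are independent. For disjoint $\alpha,\beta$ we have $S_{\alpha\cup\beta}=S_\alpha+S_\beta$, unless the right side is $\infty-\infty$. The variables $X_i=S_{\{i\}}$ are i.i.d., with law $\mu$ once $\pm\infty$ are identified. Take $W$ independent of this family. By \eqref{real}, $\mu$ is the law of $\varphi(T)$, where $T=W+S_{\{1,\dots,K\}}$. It remains to exclude atoms, so suppose that $\mu$ has one.

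Let $y=\mu(\R)$, let $J$ be the number of finite $X_i$, and let $\Omega$ be the event that $T$ is finite. Note that $b:=\mu\{0\}=\P(\Omega^c)$.

\smallskip
\textit{Step 1. There is an atom $x_0\in\R$ such that, with $t=\mu\{x_0\}/y$,}
\begin{equation}\label{s}
s:=\frac1y\,\E\Big[1_\Omega\sum_{j=0}^{J-1}t^j\Big]>1 .
\end{equation}
If $y=1$, then $\Omega$ has full measure and $J=K\ge2$, so any atom will do.

Let $y<1$. With positive probability all the $X_i$ are infinite and of the same sign, and then $T$ is infinite and $J=0$. So $y\ge b>0$, and we take $x_0=0$. Since $K-J\ge1$ on $\Omega^c$, the same event shows that $\E[(K-J)1_{\Omega^c}]>b$. As $\E J=Ky$,
$$
\E[J1_\Omega]=Ky-Kb+\E[(K-J)1_{\Omega^c}]>Ky-(K-1)b .
$$
For $1\le J\le K$ and $0\le t\le1$ we have
$$
\big(K-(K-1)t\big)\sum_{j=0}^{J-1}t^j\ \ge\ \big(J-(J-1)t\big)\sum_{j=0}^{J-1}t^j
=J+\sum_{j=1}^{J-1}(t^j-t^J)\ \ge\ J .
$$
Taking $t=b/y$, we get $s\ge\E[J1_\Omega]/(Ky-(K-1)b)>1$.

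\smallskip
\textit{Step 2. The measure $\mu$ is purely atomic, and it has $O(\log(1/\e))$ atoms of mass at least $\e$, as $\e\to0$.}

Let $m(k)=\inf\{\mu(\R\setminus F):\#F\le k\}$, and fix $F\subset\R$ with $\#F\le k$. Then $\varphi(T)\in\R\setminus F$ whenever $T$ is finite and avoids $F'=\varphi^{-1}(F)\cup\{0\}$.

Condition on $W$, on the set $\alpha$ of indices for which $X_i$ is finite, and on $S_{\alpha^c}$. These data determine $J$ and $\Omega$. Given them, the $X_i$, $i\in\alpha$, are independent with law $y^{-1}\mu|_\R$. On $\Omega$, and for $0\le j<J$, consider the event that the first $j$ of these variables equal $x_0$, the next one does not, and $T\notin F'$. These events are disjoint. Once all other variables are fixed, the $(j+1)$-st only has to avoid at most $k+2$ points. So the $j$-th event has conditional probability at least $t^jm(k+2)/y$. Summing over $j$ and averaging, we obtain
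$$
m(k)\ge s\,m(k+2).
$$
By \eqref{s}, $m(k)$ decays exponentially. If $\R$ contains more than $k$ atoms of mass at least $\e$, then $m(k)\ge\e$. This proves Step 2.

\smallskip
\textit{Step 3. Contradiction.}
With positive probability all $X_i$ equal $x_0$, and then $\varphi(T)=\varphi(W+Kx_0)$. By Step 2, $W$ is therefore purely atomic. Being non-constant, it has at least two atoms. Restricting to the event $X_2=\dots=X_K=x_0$, we find real numbers $v_1\ne v_2$ and $c\in(0,1)$ such that the bijections $g_i(x)=\varphi(x+v_i)$ of $\Rh$ satisfy
$$
\mu\{g_i(x)\}\ge c\,\mu\{x\},\qquad x\in\Rh,\quad i=1,2 .
$$
Put $\cA_j=\{x\in\Rh:\mu\{x\}\ge c^j\}$, so that $g_i\cA_j\subset\cA_{j+1}$. Step 2 gives $\#\cA_j=O(j)$. Hence there is $B$ such that $\#\cA_{j+1}\le\#\cA_j+B$ for infinitely many $j$.

For such $j$, the set $g_1\cA_j\setminus g_2\cA_j$ has at most $B$ points. So at most $B$ points $x\in\cA_j$ satisfy $x+v\notin\cA_j$, where $v=v_1-v_2$. Thus $\cA_j\cap\R$ is a union of at most $B$ arithmetic progressions with step $v$. In particular $\cA_j$ has at most $B'$ points in $I=[-|v_1|-1,|v_1|+1]$, where $B'$ does not depend on $j$. But $g_1$ maps $\Rh\setminus I$ into $I$, so
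$$
\#(\cA_j\setminus I)\le\#(\cA_{j+1}\cap I)\le B'+B .
$$
We conclude that the set $\cA$ of all atoms is finite. Then $g_1\cA=g_2\cA=\cA$, so $\cA+v=\cA$. This is impossible, because $\cA$ contains the real point $x_0$.
\end{proof}

To measure concentration at scale $r>0$, we put, for a finite measure $\nu$ on $\R$,
\begin{align*}
Q_\nu(r)&=\iint\Big(1-\frac{|x-x'|}r\Big)^+d\nu(x)\,d\nu(x')\\
&=\frac1r\int\nu\big([x,x+r)\big)^2dx
=\frac r{2\pi}\int|\hat\nu(u)|^2\sinc^2\Big(\frac{ru}2\Big)\,du .
\end{align*}
Here $\hat\nu(u)=\int e^{iux}d\nu(x)$ and $\sinc x=\sin x/x$. The first two expressions and Minkowski's inequality give the following properties, where $L$ is a positive integer.
\begin{enumerate}
\item[(Q1)] $Q_\nu(r)$ is nondecreasing in $r$ and in $\nu$, and $Q_\nu(Lr)\le LQ_\nu(r)$.
\item[(Q2)] $\sqrt{Q_\nu(r)}$ is subadditive under sums and integrals of measures. In particular $Q_{\nu*\nu'}\le Q_\nu$ for every probability measure $\nu'$.
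\item[(Q3)] If $|g(t)-g(t')|\ge|t-t'|/L$ on a set carrying $\nu$, then $Q_{g_*\nu}(r)\le LQ_\nu(r)$.
\end{enumerate}

\begin{lem}\label{moment}
Every limit law $\mu$ satisfies $\int\log^+|x|\,d\mu(x)<\infty$.
\end{lem}

\begin{proof}
Let $\rho=\omega*\mu^{*K}$. Let $T,T'$ be independent with law $\rho$, and put $X=\varphi(T)$, $X'=\varphi(T')$. Write $Q=Q_\mu$. By Lemma \ref{atoms}, $Q(r)\to0$ as $r\to0$. In this proof constants may depend on $\mu$.

\smallskip
\textit{Step 1. Tails.}
Let $I$ be an interval of length $r$ and let $D_j=[jr,(j+1)r)$. By the Cauchy--Schwarz inequality,
$$
(\mu*\mu)(I)\le\sum_j\mu(D_j)\mu(I-D_j)\le3\sum_j\mu(D_j)^2\le6Q(2r)\le12Q(r).
$$
The same bound holds for $\rho(I)$. Now $|X|>t$ means $|T|<1/t$. Also $\P(|T|>t)\le K\P(|X|>t/2K)$ for $t\ge2M$. By (Q1) we obtain
\begin{equation}\label{tails}
\P(|X|>t)+\P(|T|>t)\le CQ(1/t),\qquad t\ge1 .
\end{equation}

\smallskip
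\textit{Step 2. There is $\delta>0$ such that $Q_\rho(r)\le(1-\delta)Q(r)$ for all $r\le1$.}

Let $f(x)=\mu([x,x+r))$ and $f_\rho(x)=\rho([x,x+r))$. Let $\sigma$ be the supremum of $\|f\|_{L^2(I)}$ over intervals $I$ of length $3$. Since $f_\rho$ is an average of translates of $f$, also $\|f_\rho\|_{L^2(I)}\le\sigma$ for these $I$. We have $\mu=\mu|_{[-1,1]}+\varphi_*(\rho|_{(-1,1)})$, and $\varphi$ increases distances on $(-1,1)\setminus\{0\}$. So (Q2) and (Q3) give
$$
\|f\|_2\le\|f\|_{L^2[-2,1]}+\|f_\rho\|_{L^2[-2,1]}\le2\sigma .
$$
Fix $I$ of length $3$ with $\|f\|_{L^2(I)}\ge\|f\|_2/3$.

Let $W'$ be an independent copy of $W$. Choose $v_0\in(0,1]$ such that $\kappa:=\P(|W-W'|\ge v_0)>0$, and put $\ell=\lceil144/v_0\rceil$. If $|v|\ge v_0$, no point lies in more than $4/v_0$ of the intervals $I+jv$. Hence $\|f\|_{L^2(I+jv)}\le\|f\|_2/6$ for some $0\le j<\ell$. It follows that
$$
\ell\,\|f-f(\cdot+v)\|_2\ge\|f-f(\cdot+jv)\|_{L^2(I)}\ge\|f\|_2/6 .
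$$
Since $\|f_\rho\|_2\le\|f*\omega\|_2$, we conclude that
$$
\|f\|_2^2-\|f_\rho\|_2^2\ge\frac12\,\E\|f(\cdot-W)-f(\cdot-W')\|_2^2\ge\frac{\kappa}{72\ell^2}\|f\|_2^2 .
$$

\smallskip
\textit{Step 3. Summation over scales.}
Put $\Delta=|T-T'|$ and $Y=\max\{1,\min(|T|,|T'|)\}$. Then $|X-X'|=\Delta/|TT'|$ and $|TT'|\le Y(Y+\Delta)$. Therefore
$$
\log^+\frac1{|X-X'|}\le\log^+\frac1\Delta+2\log Y+\log2 .
$$
For $u>0$, the integral $\int_{e^{-n}}^1(1-u/r)^+\frac{dr}r$ differs from $\min\{\log^+(1/u),n\}$ by at most $1$. Truncate the last display at $n$ and take expectations. Using Step 2 and \eqref{tails}, we get
\begin{align*}
\delta\int_{e^{-n}}^1Q(r)\frac{dr}r
&\le\int_{e^{-n}}^1\big(Q(r)-Q_\rho(r)\big)\frac{dr}r
\le C+2\,\E\min\{\log Y,n\}\\
&=C+2\int_1^{e^n}\P(|T|>t)^2\frac{dt}t
\le C+C\int_{e^{-n}}^1Q(r)^2\frac{dr}r .
\end{align*}
As $Q(r)\to0$, the part of the last integral near $0$ can be absorbed in the left side. Thus $\int_0^1Q(r)\,dr/r<\infty$, and the lemma follows from \eqref{tails}.
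\end{proof}

From Theorem \ref{dich} and Lemmas \ref{atoms} and \ref{moment} we obtain:

\begin{cor}\label{ac}
Every limit law is an absolutely continuous measure on $\R$.
\end{cor}

We now transfer this regularity from the limit to the measures $\mu_z$. For a probability measure $\nu$ on $\R$ and $R>0$ put
$$
A_\nu(R)=1+RQ_\nu(1/R)=1+\frac1{2\pi}\int|\hat\nu(u)|^2\sinc^2\Big(\frac u{2R}\Big)\,du .
$$
This number is finite, and
\begin{equation}\label{A}
A_\nu(tR)\le tA_\nu(R)\quad(t\ge1),\qquad\int_{|u|\le R}|\hat\nu(u)|^2du\le8A_\nu(R).
\end{equation}

\begin{lem}\label{doubling}
There is $C_0=C_0(K,M)$ such that $A_{\mu_z}(R)\le C_0A_{\mu_z*\mu_z}(R)$ for all $z$ under consideration and all $R>0$.
\end{lem}

\begin{proof}
Let $\rho=\omega_z*\mu_z^{*K}$. It is the law of the independent sum
$$
T=(E-V)+X_0+X_1+\dots+X_K,
$$
where $X_0$ has law $P_{i\eta}$ and $X_1,\dots,X_K$ have law $\mu_z$. Write $X_i=\varphi(T_i)$, and let $\rho_i$ be the law of $T_i$. By \eqref{real}, $\rho_i=\rho$ for $i\ge1$. The law $\rho_0=P_{i/\eta}$ has density at most $1$, so $Q_{\rho_0}(r)\le r$.

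Fix an integer $L\ge2(K+1)+2M$. At least one of the events
$$
\{|T|\le L\},\qquad\{|T|\le L|X_i|\}\quad(0\le i\le K)
$$
occurs, since otherwise $L<|T|\le M+|T|/2$. We estimate the law of $\varphi(T)$ restricted to each of them.

For $|t|,|t'|\le L$ we have $|\varphi(t)-\varphi(t')|\ge|t-t'|/L^2$. By (Q3), the law restricted to the first event has $Q\le L^2Q_\rho$.

For the event with index $i$, condition on $T-X_i=s$. Then $\varphi(T)=g(T_i)$ with $g(t)=t/(1-st)$, and on this event $|1-sT_i|=|T|/|X_i|\le L$. Since
$$
|g(t)-g(t')|=\frac{|t-t'|}{|1-st|\,|1-st'|},
$$
the restricted conditional law has $Q\le L^2Q_{\rho_i}$, again by (Q3). Integrating over $s$ and adding, we get from (Q1) and (Q2)
$$
\sqrt{Q_{\mu_z}(r)}\le L\Big((K+1)\sqrt{Q_\rho(r)}+\sqrt r\Big).
$$
Finally $Q_\rho\le Q_{\mu_z*\mu_z}$, because $K\ge2$. Take $r=1/R$.
\end{proof}

\begin{lem}\label{vdc}
For each $L>1$ there is $C_L$ with the following property. If $\mu_z\{1/L\le|x|\le L\}\ge1-\e$, then
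$$
|\hat\mu_z(\xi)|\le\e+C_L|\xi|^{-1/2}A_{\mu_z}(|\xi|),\qquad|\xi|\ge1 .
$$
\end{lem}

\begin{proof}
Choose a smooth function $0\le\chi\le1$, compactly supported in $\R\setminus\{0\}$ and equal to $1$ on the $\varphi$-invariant set $\{1/L\le|t|\le L\}$. Let $\rho=\omega_z*\mu_z^{*K}$. By \eqref{real}, $\hat\mu_z(\xi)$ differs by at most $\e$ from
$$
\int e^{i\xi\varphi}\chi\,d\rho=\frac1{2\pi}\int k(u)\hat\rho(u)\,du,\qquad
k(u)=\int e^{i(\xi\varphi(t)-ut)}\chi(t)\,dt .
$$
On the support of $\chi$, $|\varphi''|$ is bounded below. Van der Corput's lemma \cite[VIII.1.2]{St} gives $|k(u)|\le C|\xi|^{-1/2}$ for all $u$. For $|u|\ge C'|\xi|$ with $C'$ large, the derivative of the phase has modulus at least $|u|/2$, and two integrations by parts give $|k(u)|\le Cu^{-2}$. The constants depend only on $L$. Since $|\hat\rho|\le|\hat\mu_z|^2$, the integral is bounded by
$$
C|\xi|^{-1/2}\int_{|u|\le C'|\xi|}|\hat\mu_z(u)|^2du+C|\xi|^{-1}.
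$$
Now use \eqref{A} and $A_{\mu_z}\ge1$.
\end{proof}

\begin{prop}\label{unif}
There are $\eta_0>0$ and $D<\infty$ such that $\|p_z\|_2^2\le D$ whenever $|E|\le M_0$ and $0<\eta\le\eta_0$.
\end{prop}

\begin{proof}
Suppose not. Then there are $z_n\to E\in\R$ such that $\|p_{z_n}\|_2\to\infty$ and $\mu_n:=\mu_{z_n}$ converges to a limit law $\mu$. Write $A_n=A_{\mu_n}$. Fix $\e>0$ and $\Lambda\ge1$ with
$$
C_0(4\e^2+21/\Lambda)\le1/2 .
$$
By Corollary \ref{ac}, there is $L$ such that $\mu_n\{1/L\le|x|\le L\}\ge1-\e$ for large $n$. By the same corollary and the Riemann--Lebesgue lemma, there is $R_1\ge1$ such that $|\hat\mu(u)|\le\e$ for $|u|\ge R_1$. Put
$$
D_1=2C_0(1+R_1),\qquad R_2=\max\{R_1,(2\Lambda D_1C_L/\e)^2\}.
$$
For $R\ge R_2$ and large $n$, consider the statement
$$
(*_R)\qquad|\hat\mu_n(u)|\le2\e\quad\text{for }R_1\le|u|\le\Lambda R .
$$

We claim first that $(*_R)$ implies $A_n(R)\le D_1$. In the integral defining $A_{\mu_n*\mu_n}(R)$, the range $|u|\le R_1$ contributes at most $R_1$. The range $R_1\le|u|\le\Lambda R$ contributes at most $4\e^2A_n(R)$. By \eqref{A}, the remaining range contributes at most
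$$
\frac1{2\pi}\sum_{j\ge0}\Big(\frac2{2^j\Lambda}\Big)^2\,8A_n(2^{j+1}\Lambda R)\le\frac{21}\Lambda A_n(R).
$$
Lemma \ref{doubling} now gives $A_n(R)\le C_0(1+R_1)+A_n(R)/2$, which proves the claim.

Next, $(*_R)$ implies $(*_{2R})$. Indeed, for $R\le|u|\le2\Lambda R$, the claim and \eqref{A} give $A_n(|u|)\le2\Lambda D_1$. By Lemma \ref{vdc},
$$
|\hat\mu_n(u)|\le\e+2\Lambda D_1C_LR^{-1/2}\le2\e .
$$

Since $\hat\mu_n\to\hat\mu$ uniformly on compact sets, $(*_{R_2})$ holds for all large $n$. For these $n$, induction gives $A_n(2^jR_2)\le D_1$ for every $j\ge0$. By Fatou's lemma and Plancherel's theorem, $\|p_{z_n}\|_2^2\le D_1$. This contradicts the choice of $z_n$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $K\ge2$ and let $V$ be any bounded real random variable. Then the density of states measure $N$ of the Anderson model on the $(K+1)$-regular tree is absolutely continuous, with a bounded density.
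\end{thm}

\begin{proof}
If $V$ is constant, $N$ is a translate of the Kesten--McKay law, with density
$$
\frac{(K+1)\sqrt{4K-x^2}}{2\pi((K+1)^2-x^2)},\qquad|x|\le2\sqrt K .
$$
This is bounded for $K\ge2$. Suppose that $V$ is not constant. The function $E\mapsto\pi^{-1}\E\im G(E+i\eta)$ is the density of $N*P_{i\eta}$. By \eqref{dos} and Proposition \ref{unif}, it is at most $D$ on $[-M_0,M_0]$ when $\eta\le\eta_0$. Letting $\eta\to0$, we get $N(I)\le D|I|$ for every open interval $I\subset(-M_0,M_0)$. Since $N$ is supported in $[-M_0+1,M_0-1]$, the theorem follows.
\end{proof}

\section{Applications to random operators and random trees.}

\textbf{4.1. Moments of the Green function.}

\medskip

The fractional moment method starts from an a priori bound, which is usually derived from the regularity of $V$ (see \cite{AW}). On $\mathbb T$, the diagonal form of this bound needs no regularity.

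\begin{cor}
Let $K\ge2$ and let $V$ be bounded and non-constant. There is $C$ such that $\P(|G(z)|>t)\le C/t$ for all $t>0$ and all $z$ with $\im z>0$. Hence $\sup_{\im z>0}\E|G(z)|^s<\infty$ for $0<s<1$.
\end{cor}

\begin{proof}
Outside the region of Proposition \ref{unif} we have $|G(z)|\le\max\{1,1/\eta_0\}$. Inside it, put $w=-1/G(z)$. If $|w|<1/t$, then $P_w([-2/t,2/t])\ge1/2$. By \eqref{dos}, the measure $\E P_w$ has density at most $D$. Therefore $\P(|w|<1/t)\le8D/t$.
\end{proof}

\medskip

\textbf{4.2. The conductance of Galton--Watson trees.}

\medskip

Consider a Galton--Watson tree with offspring variable $Z$ of mean $m\in(1,\infty)$, and let $0<\lambda<m$. Give conductance $\lambda^{-j}$ to each edge between generations $j$ and $j+1$. Let $\mathcal C_\lambda$ be the effective conductance from the root to infinity. It is almost surely positive on the event of survival \cite{Ly90}. The case $\lambda=1$ corresponds to simple random walk, and is the subject of the question in \cite{LPP}.

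\begin{thm}\label{gw}
Assume that $Z$ is not constant.

(a) Conditionally on survival, the law of $\mathcal C_\lambda$ is absolutely continuous.

(b) If moreover $Z$ is bounded and $Z\ge2$, its density is bounded and continuous.
\end{thm}

\begin{proof}
(a) Vertices with finitely many descendants do not affect $\mathcal C_\lambda$. Given survival, the other vertices form a Galton--Watson tree without leaves and with the same mean (see \cite[Chapter 5]{LP}). If the extinction probability $q$ is positive, a vertex of the new tree has exactly one child with probability $f'(q)\in(0,1)$, where $f$ is the generating function of $Z$. So the new offspring variable is again non-constant, and we may assume that $Z\ge1$.

Put $\varphi(x)=x/(\lambda+x)$, and let $\mu$ be the law of $\varphi(\mathcal C_\lambda)\in(0,1)$. By the series and parallel laws,
$$
\mathcal C_\lambda\overset d=X_1+\dots+X_Z,
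$$
where the $X_i$ are independent with law $\mu$. Theorem \ref{dich} applies with $W=0$, because $\E\log Z<\infty$. So it suffices to show that $\mu$ is not purely atomic.

Suppose that it is. Let $\beta$ be the largest mass of an atom, and let $\cA$ be the finite set of atoms of mass $\beta$. Fix $x\in\cA$ and put $s=\varphi^{-1}(x)$. Then
$$
\beta=\sum_k\P(Z=k)\,\mu^{*k}\{s\},\qquad\mu^{*k}\{s\}\le\beta .
$$
Choose $k\ge2$ with $\P(Z=k)>0$. We must have $\mu^{*k}\{s\}=\beta$, so $s-y\in\cA$ for every atom $y$ of $\mu^{*(k-1)}$. Hence the set $F$ of all atoms of $\mu$ is finite. The $k$-fold sumset of $F$ has at least $2\#F-1$ points, and $\varphi$ maps it injectively into $F$. Thus $F=\{x\}$. Then $\varphi(Zx)=x$ almost surely, with $x>0$, and $Z$ is constant. This is a contradiction.

(b) Let $\rho$ be the law of $\mathcal C_\lambda$. It is compactly supported in $[0,\infty)$, and it is the convolution of $\mu*\mu$ with a probability measure. By (Q2) and (Q3), there is $L$ such that $A_\mu(R)\le LA_{\mu*\mu}(R)$ for all $R$. By (a), there is $R_1$ such that $L|\hat\mu(u)|^2\le1/2$ for $|u|\ge R_1$. Consequently
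$$
A_\mu(R)\le L(1+R_1)+A_\mu(R)/2 .
$$
Letting $R\to\infty$, we get $\hat\mu\in L^2$. Hence $\hat\rho\in L^1$, and $\rho$ has a bounded continuous density.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAT} R. Abou-Chacra, P. W. Anderson, D. J. Thouless, \emph{A selfconsistent theory of localization}, J. Phys. C 6 (1973), 1734--1752.

\bibitem{AK} V. Acosta, A. Klein, \emph{Analyticity of the density of states in the Anderson model on the Bethe lattice}, J. Stat. Phys. 69 (1992), 277--305.

\bibitem{AW} M. Aizenman, S. Warzel, \emph{Random Operators}, Grad. Stud. Math. 168, Amer. Math. Soc., 2015.

\bibitem{BSV} C. Bordenave, A. Sen, B. Vir\'ag, \emph{Mean quantum percolation}, J. Eur. Math. Soc. 19 (2017), 3679--3707.

\bibitem{Bo} J. Bourgain, \emph{An application of group expansion to the Anderson--Bernoulli model}, Geom. Funct. Anal. 24 (2014), 49--62.

\bibitem{BG} J. Bourgain, A. Gamburd, \emph{On the spectral gap for finitely-generated subgroups of $SU(2)$}, Invent. Math. 171 (2008), 83--121.

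\bibitem{CKM} R. Carmona, A. Klein, F. Martinelli, \emph{Anderson localization for Bernoulli and other singular potentials}, Comm. Math. Phys. 108 (1987), 41--66.

\bibitem{CS} W. Craig, B. Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. 90 (1983), 207--218.

\bibitem{FH} D.-J. Feng, H. Hu, \emph{Dimension theory of iterated function systems}, Comm. Pure Appl. Math. 62 (2009), 1435--1500.

\bibitem{Fu} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963), 377--428.

\bibitem{Kl} A. Klein, \emph{Extended states in the Anderson model on the Bethe lattice}, Adv. Math. 133 (1998), 163--184.

\bibitem{LL} F. Ledrappier, P. Lessa, \emph{Exact dimension of Furstenberg measures}, arXiv:2105.11712.

\bibitem{Ly90} R. Lyons, \emph{Random walks and percolation on trees}, Ann. Probab. 18 (1990), 931--958.

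\bibitem{Ly} R. Lyons, \emph{Singularity of some random continued fractions}, J. Theoret. Probab. 13 (2000), 535--545.

\bibitem{LPP} R. Lyons, R. Pemantle, Y. Peres, \emph{Unsolved problems concerning random walks on trees}, in: Classical and Modern Branching Processes, IMA Vol. Math. Appl. 84, Springer, 1997, 223--237.

\bibitem{LP} R. Lyons, Y. Peres, \emph{Probability on Trees and Networks}, Cambridge Univ. Press, 2016.

\bibitem{Ma} G. W. Mackey, \emph{Borel structure in groups and their duals}, Trans. Amer. Math. Soc. 85 (1957), 134--165.

\bibitem{MU} E. Mihailescu, M. Urba\'nski, \emph{Random countable iterated function systems with overlaps and applications}, Adv. Math. 298 (2016), 726--758.

\bibitem{MD} J. Miller, B. Derrida, \emph{Weak-disorder expansion for the Anderson model on a tree}, J. Stat. Phys. 75 (1994), 357--388.

\bibitem{SVW} C. Shubin, R. Vakilian, T. Wolff, \emph{Some harmonic analysis questions suggested by Anderson--Bernoulli models}, Geom. Funct. Anal. 8 (1998), 932--964.

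\bibitem{ST} B. Simon, M. Taylor, \emph{Harmonic analysis on $SL(2,\R)$ and smoothness of the density of states in the one-dimensional Anderson model}, Comm. Math. Phys. 101 (1985), 1--19.

\bibitem{SSU} K. Simon, B. Solomyak, M. Urba\'nski, \emph{Invariant measures for parabolic IFS with overlaps and random continued fractions}, Trans. Amer. Math. Soc. 353 (2001), 5145--5164.

\bibitem{St} E. M. Stein, \emph{Harmonic Analysis}, Princeton Univ. Press, 1993.

\bibitem{We} F. Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B 44 (1981), 9--15.

\end{thebibliography}

\end{document}
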